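\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{\bf The volume--temperature law of the standard map and its exact order of accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
Abstract
\end{center}

\noindent For all large values of the stochasticity parameter $K$, we prove that the complement of the chaotic sea of the standard map is concentrated at the classical orbits of periods 1, 2 and 4, up to an area $K^{-3+\varepsilon}$. This establishes Shevchenko's relations between the volume and the dynamical temperature of the sea, and corrects them where two families of islands coexist. The exponent 3 is optimal.

\section{Introduction}

The standard map is the basic model of a Hamiltonian system whose phase space is divided between regular and chaotic motion~\cite{C79}. It is the area-preserving map $f$ of the torus defined by
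\begin{equation}
y_{j+1}=y_j+\frac{K}{2\pi}\sin 2\pi x_j,\qquad x_{j+1}=x_j+y_{j+1}\pmod 1 .
\end{equation}

Baldovin and coauthors~\cite{B04,BBT04} proposed the variance of the momentum as a ``dynamical temperature''. We use the normalization
\begin{equation}
T=12\left(\langle y^2\rangle-\langle y\rangle^2\right),\qquad 0\le y<1 .
\end{equation}
Shevchenko~\cite{S} computed $T$ and the area $\mu$ of the main chaotic domain, and found
\begin{equation}
T\approx 1-\gamma(1-\mu)\approx\mu^\gamma .
\label{law}
\end{equation}
Here $\gamma=-1$, $2$ and $1/2$ for the islands of period 2, the accelerator modes and the islands of period 4, respectively. He explained these values under the assumption that only those islands are missing from the chaotic domain, and left a rigorous confirmation open.

The islands themselves are well understood. They appear near $K=\pi n$, have area of order $K^{-2}$, and are described by H\'enon maps~\cite{C79,KRW,GL00,MSV,NCS}. The difficulty is to control everything else, since many other islands can occur~\cite{D94}. Even the existence of a chaotic component of positive area for large $K$ was proved only recently, in a preprint by OpenAI~\cite{O26}. Slijep\v{c}evi\'c~\cite{Sl26} then showed that the points with Lyapunov exponent below $c\ln K$, $c<1$, have area $O(1/\ln K)$. The effect in Eq.~(\ref{law}) is of order $K^{-2}$, so even an upper bound of that order on $1-\mu$ would not decide the question.

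In this paper we locate the complement of the chaotic sea up to an area $K^{-3+\varepsilon}$, for every large $K$. We deduce the relations between $\mu$ and $T$, and show that the exponent 3 cannot be increased.

\section{The chaotic domain and the island windows}

We write $|E|$ for the area of a set $E$. The \emph{chaotic sea} $S$ is the ergodic component of area $\mu>1/2$; its existence is part of Theorem~\ref{t1}. Its complement is $R$. Angle brackets denote averages over $S$. They equal the time averages along almost every orbit in $S$.

Let $n$ be an integer nearest to $K/\pi$, and define the detuning
\begin{equation}
a=\tfrac12K(K-\pi n).
\end{equation}
Given a constant $C_0$, let $U_0$ be the $C_0/K$-neighborhood of the two points $(x,y)=(\pm\frac14,0)$, and $U_{1/2}$ that of $(\pm\frac14,\frac12)$. The accelerator modes lie in $U_0$ and the 2-periodic orbits in $U_{1/2}$. The 4-periodic orbits alternate between these sets.

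\begin{theorem}\label{t1}
There is $C_0$ such that, for every $\varepsilon>0$ and all $K\ge K_0(\varepsilon)$, the sea $S$ exists, its Lyapunov exponent is at least $0.9\ln K$, and
\[
|R\setminus(U_0\cup U_{1/2})|\le K^{-3+\varepsilon}.
\]
If $|a|>C_0$, then $1-\mu\le K^{-3+\varepsilon}$.
\end{theorem}

\section{Asymptotic relations between volume and dynamical temperature}

Put $\mu_0=|R\cap U_0|$ and $\mu_{1/2}=|R\cap U_{1/2}|$.

\begin{theorem}\label{t2}
For every $\varepsilon>0$ and all large $K$,
\begin{align}
T&=1-2\mu_0+\mu_{1/2}+O(K^{-3+\varepsilon}),\label{two}\\
\mu&=1+\langle\cos4\pi y\rangle+O(K^{-3+\varepsilon}).\label{univ}
\end{align}
Moreover, $T=\mu^\gamma+O(K^{-3+\varepsilon})$, where
\begin{enumerate}
\item[(i)] $\gamma=1/2$ if $n$ is odd;
\item[(ii)] $\gamma=-1$ if $n$ is even and $a\le-1/\ln K$;
\item[(iii)] $\gamma=2$ if $n$ is even and $a\ge2.7$.
\end{enumerate}
\end{theorem}

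\begin{theorem}\label{t3}
In (a) and (b), fix $a$ outside a certain countable set and let $n$ be large. The constant $c>0$ may depend on $a$.
\begin{enumerate}
\item[(a)] For odd $n$ and $-1<a<0$, both $\mu_0$ and $\mu_{1/2}$ exceed $cK^{-2}$. For even $n$, one has $\mu_0\ge cK^{-2}$ if $0<a<4$, and $\mu_{1/2}\ge cK^{-2}$ if $-4<a<1$.
\item[(b)] For even $n$ and $0<a<4$, one has $T-\mu^2\ge cK^{-3}$.
\item[(c)] For every large $m$ there is a $K$, with $K-2\pi m$ of order $K^{-1/2}$, at which $f$ has a chain of three islands, each of area at least $cK^{-3}$. At least one of them lies outside $U_0\cup U_{1/2}$.
\end{enumerate}
\end{theorem}

By (a), the errors in Theorem~\ref{t2} are smaller than the effect by almost a full power of $K$. By (b) and (c), the exponent 3 is optimal in Theorems~\ref{t2} and~\ref{t1}. For even $n$ and $0<a<1$, the accelerator modes coexist with the period-doubled descendants of the 2-periodic orbits. There (a) and Eq.~(\ref{two}) show that $(1-T)/(1-\mu)$ stays away from both $-1$ and $2$. Thus the law $T=\mu^2$ fails at the leading order in the first quarter of the accelerator window.

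\section{Theoretical derivation}

We show that almost all of $R$ consists of orbits that return often to the lines $x=\pm\frac14$, and then measure these orbits.

Throughout, $K$ is large and $\ell=\lceil\ln^2K\rceil$. Fix a small $\eta>0$. The constants $C,c>0$ may depend on $\eta$, and $\asymp$ means equality up to such constants. We write $X\lesssim Y$ if $X\le CK^{\varepsilon(\eta)}Y$, where $\varepsilon(\eta)\to0$ as $\eta\to0$. A set is \emph{negligible} if its area decays faster than every power of $K$.

\subsection{Visits and passages}

The map is equivalent to the recurrence
\[
x_{j+1}+x_{j-1}\equiv\phi(x_j)\pmod1,\qquad \phi(x)=2x+\frac K{2\pi}\sin2\pi x .
\]
The area element is $dx_j\,dx_{j+1}$ for any $j$, and every statement has a time-reversed version. Put $v=\phi'$ and $v_j=v(x_j)$. Write $x_j\equiv s_j/4+\xi_j$ with $s_j=\pm1$ and $|\xi_j|\le1/4$, and put $u_j=K|\xi_j|$. Then $4u_j-2\le|v_j|\le2\pi u_j+2$. With $\Delta=a/(\pi K)\in[-\frac14,\frac14]$ and $q(\xi)=(K/\pi)\sin^2\pi\xi$, the recurrence reads
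\begin{equation}
\xi_{j+1}+\xi_{j-1}-2\xi_j-s_j\bigl(\Delta-q(\xi_j)\bigr)\equiv\frac{n+1}2-\frac{s_{j+1}+s_{j-1}}4\pmod1 .
\label{rec}
\end{equation}
The right side is a multiple of $1/2$. If $u_j\le\sqrt K/10$, then $3u_j^2\le Kq(\xi_j)\le\pi u_j^2$ and $|\Delta-q(\xi_j)|<1/3$. Hence, with $P_j=|a/\pi-Kq(\xi_j)|$,
\begin{equation}
u_{j+1}+u_{j-1}\ge\tfrac12P_j-2u_j,\qquad |u_{j+1}-u_{j-1}|\le P_j+2u_j .
\label{uu}
\end{equation}
Put $A=1+|a|$. These inequalities give the following \emph{escape rule}.

\medskip\noindent
{\it If $10\sqrt A\le u_j\le\sqrt K/10$, then one of $u_{j\pm1}$ exceeds $u_j$. If also $u_{j-1}\le u_j$, then $u_j^2\le u_{j+1}\le4u_j^2$.}
\medskip

Call $K$ \emph{resonant} if $A\le K^\eta$. Put $H=K^\eta$ in that case and $H=K^{\eta/4}$ otherwise. A time $j$ is a \emph{visit} if $u_j\le H$.

\begin{lemma}\label{cyl}
Let $I_0,\dots,I_{m-1}$ be intervals on which $|v|\ge2$, with $I_j$ and $\phi(I_j)$ of length at most $1/4$. The set $\{x_j\in I_j,\ 0\le j<m\}$ has area at most $\prod_j(2/\min_{I_j}|v|)$.
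\end{lemma}

\begin{proof}
Take two such orbits with the same $x_{-1}$. Their differences satisfy $\delta_{j+1}=\bar v_j\delta_j-\delta_{j-1}$ exactly, with $\bar v_j\in v(I_j)$, because no term exceeds $1/4$. Define $\delta_m$ by the same formula. Then $1/2\ge|\delta_m|\ge|\delta_0|\prod(|\bar v_j|-1)$. Integrate over $x_{-1}$.
\end{proof}

A \emph{passage} $p$ is an orbit segment $\bar x_0,\dots,\bar x_b$ with $2\le b\le\ell^2$, with $\bar x_0,\bar x_b\in\{\pm\frac14\}$, and with $\bar u_j\ge H/2$ for $0<j<b$. Its \emph{entry} is $\bar x_1$, its \emph{exit} is $\bar x_{b-1}$, and its expansion is $\Lambda_p=\prod_{0<j<b}|v(\bar x_j)|$.

Suppose the ends of any segment with interior $u_j\ge H/2$ are moved by at most $H/K$. The equations $x_j=\phi^{-1}(x_{j-1}+x_{j+1})$, with local inverses, define a contraction. They have a unique solution that moves the interior points by at most $2/K$. Hence each orbit segment joining successive visits, of length $2\le b\le\ell^2$, is the continuation of a passage. We say that it \emph{follows} that passage. For the continuation $x_1=\alpha_p(x_0,x_b)$ one has
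\begin{equation}
|\partial_{x_0}\alpha_p|\le\frac C{\bar u_1},\qquad
|\partial^2_{x_0}\alpha_p|\le\frac{CK}{\bar u_1^3},\qquad
|\partial_{x_b}\alpha_p|\asymp\frac1{\Lambda_p}.
\label{al}
\end{equation}
Indeed, $G_j=\partial x_j/\partial x_0$ satisfies $|G_j|\le\prod_{0<i\le j}2/|v_i|$, and $\partial^2_{x_0}\alpha_p=-\sum_j\phi''(x_j)G_j^3$. Also, $1/\partial_{x_b}\alpha_p$ is a tridiagonal determinant, equal to $\prod v(\bar x_j)(1+O(1/H))$. The same estimates hold for $x_{b-1}=\beta_p(x_0,x_b)$ with time reversed. Consequently, the orbits that follow $p$ from time 0, with $x_0$ and $x_b$ in given sets of lengths $d/K$ and $d'/K$, have area at most
\begin{equation}
C\,dd'/(K^2\Lambda_p).
\label{area}
\end{equation}

Partition $\{u\ge H/2\}$ into $O(\ln K)$ \emph{basic intervals}. Each has length at most $1/4$ and at most $C\min|v|/K$, and $v$ varies on it by a factor of at most 2.

\begin{lemma}\label{count}
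The number of passages with $\Lambda_p\le\lambda$ and entry in an interval $I$ is $\lesssim1+\lambda|I|$.
\end{lemma}

\begin{proof}
Let $k=\lceil4/\eta\rceil$. Sort the passages by $b$, by their ends, and by the basic intervals containing their last $k$ interior points. There are $\lesssim1$ classes. Suppose two passages in one class have entries differing by $\delta_1$, with $0<|\delta_1|\le c/\lambda$. Lift both to the real line. Their differences satisfy $\delta_0=0$ and $\delta_{j+1}=\bar v_j\delta_j-\delta_{j-1}$, where $\bar v_j$ is a divided difference of $\phi$.

Inductively, $|\delta_j|$ increases and is at most $2\cdot3^k|\delta_1|\prod_{0<i<j}|v_i|$. Indeed, before the last $k$ points this bound is below $1/K$ for small $c$, so $\bar v_j=v_j+O(1)$. At the last $k$ points it is below $1/4$, so $\frac12\le\bar v_j/v_j\le2$. Thus $0<|\delta_b|<1$, although $\delta_b$ is an integer. So the entries in one class are $c/\lambda$-separated.
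\end{proof}

Summing over dyadic values of $\lambda$ gives $\sum_p1/\Lambda_p\lesssim1$. Call $p$ \emph{wide} if $\Lambda_p<\sqrt K/10$, and \emph{thin} otherwise. If $\Lambda_p\le\lambda$, the entry of $p$ is within $\lambda/K$ of $\pm\frac14$. So there are $\lesssim1$ wide passages.

Divide the circle into $\lceil K\rceil$ equal cells. Let $W(E)$ be the sum of $1/\Lambda_p$ over the thin passages with entry in the cell $E$. Then
\begin{equation}
\sum_EW(E)^2\lesssim K^{-1}.
\label{L2}
\end{equation}
To see this, keep only the passages with $\lambda/2<\Lambda_p\le\lambda$; there are $\lesssim1$ such dyadic ranges. For $\sqrt K/10\le\lambda\le K$, Lemma~\ref{count} gives $\max W\lesssim1/\lambda$ and $\sum W\lesssim\lambda/K$. For $\lambda\ge K$ it gives $\max W\lesssim1/K$ and $\sum W\lesssim1$.

\subsection{The deficit of growth}

Following Ref.~\cite{O26}, put $M=K+4$ and, for $i\le j$,
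\begin{gather*}
\Phi_j=\begin{pmatrix}v_j&-1\\1&0\end{pmatrix},\qquad \Phi(i,j)=\Phi_{j-1}\cdots\Phi_i,\\
g(i,j)=g(j,i)=\log_M\|\Phi(i,j)\|,\qquad D(i,j)=j-i-g(i,j).
\end{gather*}
The \emph{deficit} $D$ satisfies $0\le D(i,j)\le j-i$. For $i\le t\le j$,
\[
D(i,t)+D(t,j)\le D(i,j)\le D(i,t)+2(j-t).
\]
A \emph{cancellation} $(t,r)$ is the event that $D(t-r,t)$, $D(t,t+r)$ and $g(t-r,t+r)$ are all at most $\delta r$. We quote the following result of Ref.~\cite{O26}, proved again with explicit constants in Ref.~\cite{Sl26}.

\medskip\noindent
{\bf Cancellation estimate.} {\it There are constants $\delta\in(0,1)$ and $C,c>0$ such that, for all large $K$, all $t$ and all $r\ge1$, the cancellation $(t,r)$ has area at most $Ce^{-cr}$.}
\medskip

The next lemma is the truncation argument of the same papers.

\begin{lemma}\label{trunc}
If $i\le t\le j$, $D(i,j)\ge L\ge20/\delta$ and $D(i,t)+D(t,j)\le\delta L/20$, then the cancellation $(t,\lceil L/4\rceil)$ occurs.
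\end{lemma}

\begin{proof}
Put $(i|j)=\frac12\bigl(g(i,t)+g(t,j)-g(i,j)\bigr)$. The numbers $2g\ln M$ are distances between points of the hyperbolic plane, so $(i|j)\ge\min\{(i|k),(k|j)\}-O(1/\ln M)$ for any three times. With $r=\lceil L/4\rceil$, the hypotheses give $r\le(i|j)\le\min(t-i,j-t)$. They also show that $(t-r|i)$ and $(t+r|j)$ are at least $r-\delta L/20$. Hence $(t-r|t+r)\ge r-\delta L/20-1/2$, and $g(t-r,t+r)\le\delta L/10+1\le\delta r$. The two deficits are at most $\delta r$ by monotonicity.
\end{proof}

Put $\theta=1/10$.

\begin{lemma}\label{field}
(a) If $D(k,t)\le\theta(t-k)$ for $i\le k<t$ and $D(t,k)\le\theta(k-t)$ for $t<k\le j$, then $D(i,j)\le D(i,t)+D(t,j)+\log_M8$.

(b) There is a function $\omega$ on the torus, whose supremum and Lipschitz constant tend to 0 as $K\to\infty$, with the following property. Call the solutions of $dx_0/dx_{-1}=\omega$ leaves. Suppose $D(0,j)\le\theta j$ for $1\le j\le m$ at some point. As $x_{-1}$ changes by at most 3 along its leaf, $D(0,m)$ changes by at most 1, and $|dx_j/dx_{-1}|\le CM^{-(j+1)/2}$ for $0\le j<m$.
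\end{lemma}

\begin{proof}
Let $e_j,e_j'$ be the columns of $\Phi(0,j)$. Choose $\omega_j$ so that $h_j=e_j'+\omega_je_j$ is orthogonal to $e_j$. Then $h_j=e_j^\perp/|e_j|^2$, $\omega_0=0$, $\omega_1=v_0/(1+v_0^2)$, and
\[
\omega_{j+1}-\omega_j=-\frac{(\Phi_je_j^\perp)\cdot e_{j+1}}{|e_j|^2|e_{j+1}|^2}.
\]
Also $|\nabla x_j|\le M^j$ and $|\nabla e_j|\le CM^{2j-1}$. Put $\rho_m=\min_{1\le j\le m}|e_j|M^{-(1-\theta)j}$. Where $\rho_{j+1}\ge1/8$ and $j\ge1$, these formulas give
\begin{equation}
|\omega_{j+1}-\omega_j|\le CM^{-(2-3\theta)j},\qquad
|\nabla(\omega_{j+1}-\omega_j)|\le CM^{-(1-5\theta)j}.
\label{om}
\end{equation}
For $j=0$ the bounds are $CM^{\theta-1}$ and $CM^{2\theta-1}$. Moreover $|\nabla\rho_m|\le CM^{(1+\theta)m-1}$. Take a Lipschitz cutoff $\chi$ equal to 0 below $1/8$ and to 1 above $1/4$, and put
\[
\omega=\sum_{j\ge0}\chi(\rho_{j+1})(\omega_{j+1}-\omega_j).
\]
By the bounds just given, its supremum and Lipschitz constant tend to 0.

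The hypothesis of (b) implies $|e_j|\ge\frac12\|\Phi(0,j)\|$ for $j\le m$, so that $\rho_m\ge1/2$. This follows by induction from (\ref{om}) and
\[
\|\Phi(0,j+1)\|\le(1+|\omega_j|)|e_{j+1}|+|\Phi_jh_j|,\qquad |\Phi_jh_j|\le2M^\theta .
\]
Thus $\Phi(0,m)$ differs by $1/|e_m|$ from the rank-one matrix $e_m\,(1,-\omega_m)$, with $\omega_m$ small. In (a), apply this to $\Phi(t,j)$ and, by time reversal, to the transpose of $\Phi(i,t)$. Multiplying gives $\|\Phi(i,j)\|\ge\frac18\|\Phi(t,j)\|\,\|\Phi(i,t)\|$, which proves (a).

For (b), suppose $\rho_m\ge1/4$, and let $1\le i\le j\le m$. The image at time $i$ of the tangent to the leaf is $h_i+(\omega-\omega_i)e_i$. By (\ref{om}), its norm is at most $CM^{-(1-3\theta)i}$. This bounds $|dx_{i-1}/dx_{-1}|$. The matrix $\Phi(i,j)$ sends the orthogonal vectors $e_i,h_i$ to $e_j$ and $h_j+(\omega_i-\omega_j)e_j$. Hence $\|\Phi(i,j)\|\le C|e_j|M^{-(1-3\theta)i}$. Differentiating the product defining $e_j$ along the leaf gives
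\[
\frac1{|e_j|}\left|\frac{de_j}{dx_{-1}}\right|
\le C\sum_{i\ge1}M^{-(1-3\theta)i}\,M^{1-(1-3\theta)i}\,M^{i-1}=o(1).
\]
So $|e_j|$ changes by a factor $1+o(1)$, and $\rho_m\ge1/4$ persists. Since $|e_m|\le\|\Phi(0,m)\|\le2|e_m|$ there, (b) follows.
\end{proof}

\begin{lemma}\label{ld}
Fix $L,\rho>0$ and let $m\le L\ell$. The set of points with no visit in $[0,m)$ and with $D(0,m)>\rho\ell$ is negligible.
\end{lemma}

\begin{proof}
Without visits, $\|\Phi(0,m)\|\ge\prod(|v_j|-1)$. So at least $\rho\ell/2$ of the times have $|v_j|\le K^{1-\rho/(4L)}$. Cut each basic interval into $O(1+\max v^2/K)$ pieces $I$ admissible in Lemma~\ref{cyl}. The sum of $1/\min_I|v|$ over the pieces meeting $\{|v|\le V\}$ is $O(1/H+V/K)$. Summing Lemma~\ref{cyl} over the pieces and over the choice of times bounds the area by $C^{\ell}K^{-c\ell}$.
\end{proof}

\subsection{The sea, and the orbits outside it}

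The idea that rapid growth decouples the past from the future is due to Ref.~\cite{O26}, and the use of a quadratic inequality to close the estimate is due to Ref.~\cite{Sl26}. We apply both to the first times at which the deficit becomes large.

\begin{proposition}\label{p1}
The sea $S$ exists, and its Lyapunov exponent is at least $0.9\ln K$. The points of $R$ with no visit in $[-2\ell,2\ell]$ have area $\lesssim K^{-4}$.
\end{proposition}

\begin{proof}
Put $\kappa=\delta\theta/60$. Let $\sigma<\kappa/2$ be a small constant, fixed in Step 3, with $1/\sigma$ an integer. Let $\tau^+$ be the first $j\ge1$ with $D(0,j)>\kappa j$. Define $\tau^-$ in the same way with $D(-j,0)$. Put
\begin{align*}
Q_N&=\{\ell<\tau^+\le N,\ \ell<\tau^-\le N\},\\
p_N&=\bigl|\{D(0,j)>\kappa j/2\text{ for some }\ell<j\le N\}\bigr|.
\end{align*}

\emph{Step 1: an exceptional set.} Let $B$ be the set where either $D(-\ell/\sigma,\ell/\sigma)>\sigma\ell$, or a cancellation $(t,r)$ occurs with $r\ge\sigma\ell/4$ and $|t|\le r^2$. We claim that $|B|\lesssim K^{-2}$.

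The cancellations are negligible. The points with two visits in $[-\ell/\sigma,\ell/\sigma]$ have area $\lesssim K^{-2}(1+\sum_p1/\Lambda_p)\lesssim K^{-2}$, by (\ref{area}). Otherwise, split this interval at its only visit, or at 0 if there is none. By Lemma~\ref{ld}, outside a negligible set the two deficits sum to at most $\delta\sigma\ell/20$. Lemma~\ref{trunc} then turns a total deficit above $\sigma\ell$ into one of the cancellations.

\emph{Step 2: $|Q_N|\le Cp_N^2$.} Work in the square $[-1,2]^2$ of the plane $(x_{-1},x_0)$. Label each leaf by its value at $x_{-1}=0$, and each time-reversed leaf by its value at $x_0=0$. By Gronwall's inequality, the two labels are coordinates that differ from the identity by a map with small supremum and small Lipschitz constant.

Let $E^\pm$ be the set of labels of the corresponding leaves that meet $\{\ell<\tau^\pm\le N\}\cap[0,1]^2$. Then $|Q_N|\le2|E^+||E^-|$. If $\tau^+=j>\ell$ at some point, Lemma~\ref{field}(b) with $m=j-1$ gives $D(0,j)\ge\kappa j-3>\kappa j/2$ along its leaf. Hence $|E^+|\le Cp_N$, and likewise $|E^-|\le Cp_N$.

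\emph{Step 3: $p_{N+1}\le C(|B|+|Q_N|)$.} Fix an orbit and \emph{mark} the times at which it lies in $B\cup Q_N$. Let $J$ be a time interval with $\ell/\sigma\le|J|\le N$, containing $m$ marked times. We show that
\begin{equation}
D(J)\le C_1(m+\sigma|J|),
\label{det}
\end{equation}
where $C_1$ depends only on $\delta$. Recall that a finite union of closed intervals is covered by two subfamilies, each consisting of disjoint intervals.

Let $D_*$ be the largest sum of deficits of subintervals of $J$ with disjoint interiors and lengths at most $\ell$. Group these subintervals by their left ends into blocks of length $\ell$. A block containing an unmarked time contributes at most $\sigma\ell$, and any block contributes at most $2\ell$. So $D_*\le C(m+\sigma|J|)$.

By the covering remark, at most $2\ell+4D_*/\kappa$ times in $J$ have $\min\tau^\pm\le\ell$. Call a time \emph{bad} if it is marked or has $\max\tau^\pm\le N$. An unmarked bad time has $\min\tau^\pm\le\ell$. So the number $m'$ of bad times in $J$ is at most $C(m+\sigma|J|)$.

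Next, every $I=[i,j]\subset J$ with $|I|>\ell$ and $D(I)>\theta|I|$ contains at least $\kappa|I|/2$ bad times. To prove this, let $t$ be the first time in $I$ with $\tau^+>N$, or $j$ if there is none. Let $t'$ be the last time in $[i,t]$ with $\tau^->N$, or $i$ if there is none. All times strictly between $t'$ and $t$ are bad, so we may assume $t-t'\le\kappa|I|$. Then $D(i,t)+D(t,j)\le3\kappa|I|$. Lemma~\ref{trunc} gives the cancellation $(t,\lceil\theta|I|/4\rceil)$, and every time in $I$ is marked.

Now consider the endpoints of all intervals $I\subset J$ with $D(I)>\theta|I|$. The covering remark, applied to short and long intervals separately, bounds their number by $m''=4D_*/\theta+8m'/\kappa$. Cut $J$ at every remaining time, using Lemma~\ref{field}(a). The pieces of length one contribute at most $D_*$. The longer pieces have total length at most $2m''$. So $D(J)\le D_*+2m''+|J|\log_M8$, which proves (\ref{det}).

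Fix $\sigma<\kappa/(8C_1)$. Take a point outside $B$ with $D(0,j)>\kappa j/2$ for some $\ell<j\le N+1$. Then $j>\ell/\sigma$, and $J=[0,j-1]$ has $D(J)>\kappa|J|/4$. By (\ref{det}), a fixed positive fraction of its times are marked. The maximal ergodic inequality completes Step 3.

We now have $p_\ell=0$ and $p_{N+1}\le C(|B|+p_N^2)$. By induction, $p_N\le2C|B|$ for all $N$. Therefore $Q=\bigcup_NQ_N$ has area $\lesssim K^{-4}$.

\emph{Step 4: ergodicity.} If $|v_j|\ge M^{1-\kappa}+1$ for $0\le j<\ell$, then $\tau^+>\ell$. Hence the sets $\Gamma^\pm=\{\tau^\pm=\infty\}$ have area $1-o(1)$. We use Hopf's argument. By Lemma~\ref{field}(b), the forward time average of a continuous function is constant on each leaf through $\Gamma^+$. The backward average is constant on each reversed leaf through $\Gamma^-$. The two averages agree almost everywhere. Fubini's theorem, in the coordinates of Step 2, shows that they equal a single constant almost everywhere on $\Gamma^+\cup\Gamma^-$. So $S=\bigcup_jf^j(\Gamma^+\cup\Gamma^-)$ is an ergodic component. Its exponent is at least $(1-\kappa)\ln M$.

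Finally, take a point of $R$ with no visit in $[-2\ell,2\ell]$. Outside a negligible set, $D(-2\ell,2\ell)\le\kappa\ell/4$. By the covering remark, some time $|t|\le\ell$ then has $\min\tau^\pm>\ell$. Both $\tau^\pm$ are finite on $R$, so the orbit is in $Q$ at time $t$.
\end{proof}

\subsection{Orbits with frequent visits}

This is the step that produces the exponent 3.

\begin{proposition}\label{p2}
Consider the points that have a visit among every $5\ell$ consecutive times in $[-\ell^3,\ell^3]$, and for which some time in $[-\ell,\ell]$ is not a visit. Their area is $\lesssim K^{-3}$.
\end{proposition}

\begin{proof}
Such an orbit follows passages, separated by \emph{junctions} made of consecutive visits. By invariance of area, any configuration can be moved to time 0 at the cost of a factor $\lesssim1$. At a visit, $\phi(x_j)$ is within $CH^2/K$ of $\phi(\pm\frac14)$. So $x_{j-1}$ and $s_j$ determine $x_{j+1}$ to this accuracy.

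\emph{Step 1: special visits.} Call a visit \emph{special} if it is next to another visit or is an end of a wide passage. There are $\lesssim1$ wide passages. Hence a passage starting at a special visit has its entry in one of $\lesssim1$ fixed cells. By Lemma~\ref{count}, the sum of $1/\Lambda$ over such passages with $\Lambda\ge K/H^3$ is $\lesssim1/K$. By (\ref{area}) and time reversal, we may discard an area $\lesssim K^{-3}$ and assume that
\begin{equation}
\text{every passage with a special end has }\Lambda<K/H^3 .
\label{disc}
\end{equation}

Suppose an orbit follows a passage from time 0, with $u_1\ge10\sqrt A$. The escape rule applies up to the first $k$ with $u_k>\sqrt K/10$, and $k\le C$. Since $u_j\ge u_{j+1}/(4u_j)$ for $1\le j<k$,
\begin{equation}
\Lambda\ge c\,u_1\cdots u_k\ge c\,u_k^2/u_1\ge cK/u_1 .
\label{esc}
\end{equation}
Along a wide passage, the largest $u_j$ has no larger neighbor. So all $u_j<10\sqrt A$ there.

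In the resonant case $H>10\sqrt A$, so no wide passage is followed. After two consecutive visits, (\ref{uu}) gives $u_1\le5H^2$, and (\ref{esc}) contradicts (\ref{disc}). So no remaining passage has a special end.

In the nonresonant case $H^2\le\sqrt A$. Along a wide passage, (\ref{uu}) gives $P_j\le80\sqrt A$. Hence $u_j\asymp\sqrt A$ and $\Lambda\ge c\sqrt A$. At a visit, $P_j\asymp A$. A special visit has a neighbor with $u\le10\sqrt A$, so its other neighbor has $u\asymp A$. Thus a junction has at most two visits. By (\ref{esc}), the passage containing that other neighbor has
\begin{equation}
\Lambda\ge c\Lambda_*,\qquad \Lambda_*=\max(A,K/A)\ge\sqrt K .
\label{star}
\end{equation}

\emph{Step 2: a dominant passage.} Put $r=\lceil\log_2(1/\eta)\rceil$. Start at a passage meeting $[-\ell,\ell]$. Whenever one of its $r$ neighbors on either side has an expansion more than $H$ times larger, move to that neighbor. Since $\Lambda\le M^{5\ell}$, this stops after $O(\ell)$ moves, within time $O(\ell^2)$ of 0. We obtain a passage $p$ whose $2r$ neighbors all have $\Lambda\le H\Lambda_p$.

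\emph{Step 3: neither end of $p$ is special.} Then $p$ and its two nearest neighbors are thin, and they are joined by single visits. Fix $p$. Let $x$ be the position at its right end, and let $p'$ be the next passage. Freeze the far ends of $p$ and $p'$ at their reference values $\pm\frac14$. By (\ref{al}) and dominance, the function
\[
F_{p'}(x)=\phi(x)-\beta_p(\pm\tfrac14,x)-\alpha_{p'}(x,\pm\tfrac14),
\]
reduced by a fixed integer, satisfies
\begin{equation}
|F_{p'}(x)|\le CH^2/(K\Lambda_{p'})
\label{fold}
\end{equation}
at the actual $x$. All the $F_{p'}$ are defined on the same interval. Their second derivatives have one sign and modulus at least $K$; say they are negative. Two different $F_{p'}$ never take the same value at the same point. Otherwise the two continued passages would be one orbit segment, and the passages would coincide.

The entry of $p'$ is within $CH^2/K$ of $\phi(\bar x_b)-\bar x_{b-1}$. Let $V_+(p)$ be the sum of $1/\Lambda_{p'}$ over the thin passages with such an entry. Put $\rho^2=CH^2V_+(p)$, so that (\ref{fold}) implies $|F_{p'}|\le\rho^2/K$.

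The solutions of (\ref{fold}) with $|F_{p'}'|\ge\rho$ have total length at most $4\rho/K$, summed over $p'$. The remaining solutions, for all $p'$ together, form a set of diameter at most $4\rho/K$. Indeed, let $x',x''$ be two of them, belonging to $p',p''$, with $|x'-x''|>4\rho/K$. Taylor's formula gives
\[
F_{p'}(x'')<-\rho^2/K\le F_{p''}(x''),\qquad F_{p''}(x')<-\rho^2/K\le F_{p'}(x').
\]
So $p'\ne p''$ and the two graphs cross, which is impossible.

Thus $x_b$ lies in a set of length $\lesssim V_+(p)^{1/2}/K$ that depends only on $p$. The same holds for $x_0$, with the time-reversed quantity $V_-(p)$. By (\ref{area}), the total area in this case is
\[
\lesssim\frac1{K^2}\sum_{p\ \rm thin}\frac{\sqrt{V_-(p)V_+(p)}}{\Lambda_p}
\le\frac1{K^2}\sum_{p\ \rm thin}\frac{V_-(p)}{\Lambda_p}
\le\frac1{K^2}\sum_{E\sim E'}W(E)W(E').
\]
The middle step uses the Cauchy--Schwarz inequality and time reversal. The relation $E\sim E'$ means that $E+E'$ comes within $CH^2/K$ of $\phi(\pm\frac14)$. Each cell is related to $\lesssim1$ cells, so (\ref{L2}) bounds the result by $\lesssim K^{-3}$.

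\emph{Step 4: $p$ has a special end.} Now $K$ is nonresonant. By (\ref{disc}), all $2r+1$ passages have $\Lambda\le K$. By Lemma~\ref{count}, there are $\lesssim1$ choices of $p$, and then $\lesssim1$ choices of each successive junction and neighbor. Each choice costs a factor $K^{O(\eta)}$, and $r\eta\to0$ with $\eta$. So we may fix them all. Put
\[
d_*=\max(A^{-1/2},K^{-1/4}).
\]
By Step 1, every passage has $1/\Lambda\le Cd_*$. A passage next to a junction of two visits has $1/\Lambda\le Cd_*^2$.

Suppose the visits at the far ends of the two passages adjoining a junction are confined to given intervals of length $d/K$, where $d_*\le d\le2H$. We claim that the visits of the junction are confined to boundedly many intervals of length $\lesssim\sqrt{dd_*}/K$. To prove it, freeze the far ends at points of their intervals.

For a single visit, the recurrence gives $|F(x)|\le Cdd_*/K$ for a fixed function $F$ with $|F''|\ge K$. The claim follows.

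For two visits, let $w,w'$ be the values of $K\xi$ there. The adjacent points have $u\asymp A$. Taylor's formula and (\ref{al}) give
\[
|w'-\Pi_1(w)|+|w-\Pi_2(w')|\lesssim dd_*^2+A^{-3}+K^{-2}\lesssim dd_*^2 ,
\]
where $\Pi_1,\Pi_2$ are fixed quadratic polynomials with leading coefficients $\pm\pi$. Their slopes are $\lesssim1$ in the range concerned. Hence the quartic $\Psi(w)=\Pi_2(\Pi_1(w))-w$ satisfies $|\Psi(w)|\lesssim dd_*^2$. If $t$ is measured from the vertex of $\Pi_1$, then $\Psi=\pm\pi^3t^4+c_2t^2-t+c_0$. Its complex roots have sum zero, and their third symmetric function has modulus $\pi^{-3}$. So they cannot all lie in a disk of a small fixed radius. Therefore $|\Psi(w)|\ge c\,{\rm dist}(w,{\rm roots})^3$. This confines $w$, and then $w'$, to four intervals of length $\lesssim(dd_*^2)^{1/3}\le\sqrt{dd_*}$. The claim is proved.

Start with $d=2H$ and apply the claim $r$ times, dropping the outermost junctions each time. The orbits split into boundedly many classes. In each class, both ends of $p$ are confined with $d\lesssim d_*K^{2^{-r}}\lesssim d_*$. By (\ref{star}) and dominance, $\Lambda_p\ge c\Lambda_*/H$. So (\ref{area}) bounds the area by $\lesssim d_*^2/(K^2\Lambda_*)$. Finally, $d_*^2/\Lambda_*\le1/K$, both for $A\le\sqrt K$ and for $A\ge\sqrt K$.
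\end{proof}

\subsection{Proof of Theorem~\ref{t1}}

Apply Proposition~\ref{p1} at all times $|j|\le\ell^3$, and then Proposition~\ref{p2}. Apart from an area $\lesssim K^{-3}$, the points of $R$ have visits at all times $|j|\le\ell$. Such points exist only for resonant $K$. For them, the escape rule gives
\begin{equation}
u_j<10\sqrt A\qquad\text{for }|j|\le\ell/2,
\label{trap}
\end{equation}
since otherwise $u$ would exceed $H$ within $O(\ln\ln K)$ steps.

If $A$ exceeds a large absolute constant, (\ref{uu}) and (\ref{trap}) also give $u_j\ge\sqrt A/4$ for $|j|\le\ell/2-1$. Then each $x_j$ lies in one of four intervals on which $|v|\ge\sqrt A/2$. Lemma~\ref{cyl} bounds the area by $(16/\sqrt A)^{\ell-3}$, which is negligible. If $A$ is below that constant, (\ref{trap}) and $y_0=x_0-x_{-1}$ place the point in $U_0\cup U_{1/2}$ for a suitable absolute $C_0$. It remains to take $\eta$ small in terms of $\varepsilon$. \qed

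\subsection{Proof of Theorem~\ref{t2}}

The sea is unique, so it is symmetric under $(x,y)\mapsto(-x,-y)$. Hence $\langle y\rangle=1/2$ and
\begin{equation}
\mu T=1-\int_R12(y-\tfrac12)^2,\qquad \mu\langle\cos4\pi y\rangle=-\int_R\cos4\pi y .
\label{bal}
\end{equation}
The first identity is the balance used in Ref.~\cite{S}. Up to $O(1/K)$, its integrand equals 3 on $U_0$ and 0 on $U_{1/2}$. The second integrand equals 1 on both sets, to the same accuracy. By Theorem~\ref{t1},
\[
1-\mu=\mu_0+\mu_{1/2}+O(K^{-3+\varepsilon})=O(K^{-2}).
\]
This proves (\ref{two}) and (\ref{univ}). Also $\mu^\gamma=1-\gamma(1-\mu)+O(K^{-4})$.

For (i)--(iii) we may assume $|a|\le C_0$, and need only consider points satisfying (\ref{trap}). For them the left side of (\ref{rec}) is small, so it vanishes, and $s_{j+1}=(-1)^ns_{j-1}$. The variables $w_j=\pi Ks_j\xi_j$ are bounded and obey the known H\'enon approximation~\cite{KRW,MSV}
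\begin{equation}
s_js_{j+1}w_{j+1}+s_js_{j-1}w_{j-1}=a+2w_j-w_j^2+O(K^{-2}).
\label{hen}
\end{equation}
The error bound also holds for derivatives.

(i) For odd $n$ the signs repeat as $++--$, and the orbit alternates between $U_0$ and $U_{1/2}$. Since $R$ and the area are invariant, $\mu_0=\mu_{1/2}+O(K^{-3+\varepsilon})$. Now (\ref{two}) gives $\gamma=1/2$.

(ii) For even $n$, the signs are constant for points of $U_0$. Eq.~(\ref{hen}) gives $w_{j+1}-2w_j+w_{j-1}\le-1/(2\ln K)$. Such a sequence cannot stay bounded for $|j|\le\ell/2$. So $\mu_0=O(K^{-3+\varepsilon})$.

(iii) For even $n$, the signs alternate for points of $U_{1/2}$. With $z_j=1-w_j$, Eq.~(\ref{hen}) is an $O(K^{-2})$ perturbation of
\begin{equation}
z_{j+1}+z_{j-1}=h-z_j^2,\qquad h=a+3 .
\label{hen2}
\end{equation}
Arai~\cite{A07} proved, with computer assistance, that the hyperbolic horseshoe of this family persists for all $h\ge5.699951171875$. The area that stays near a horseshoe for $m$ steps decays exponentially in $m$, at a rate given by a negative pressure~\cite{BR75}. This decay is uniform under small $C^2$ perturbations, and hence for $5.7\le h\le C_0+3$. So the points of $U_{1/2}$ satisfying (\ref{trap}) are negligible, and $\mu_{1/2}=O(K^{-3+\varepsilon})$. \qed

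\subsection{Proof of Theorem~\ref{t3}}

We use Moser's twist theorem~\cite{SM}. An elliptic point with no resonance of order at most four and a nonzero first Birkhoff coefficient is surrounded by an invariant curve. The curve persists under small smooth area-preserving perturbations. The resulting islands lie in $R$, because $S$ is ergodic.

(a) Drop the error in (\ref{hen}). The following orbits are elliptic.
\begin{itemize}
\item For constant signs: $w=\sqrt a$, for $0<a<4$.
\item For alternating signs: the fixed point $z=\sqrt{a+4}-1$ of (\ref{hen2}), for $-4<a<0$, and the 2-cycle $z=1\pm\sqrt a$, for $0<a<1$.
\item For odd $n$: $w=1\pm\sqrt{1+a}$, for $-1<a<0$. The two-step trace is $-2-4a$.
\end{itemize}
In each family the first Birkhoff coefficient is analytic in $a$, except where the multiplier is $e^{2\pi i/3}$. It has a pole there if the resonant coefficient is nonzero (see Ref.~\cite{M90}). For quadratic kicks, that coefficient is proportional to $\sum\pm\psi_j^3$ over one period, where $\psi_j$ is the Floquet solution.

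For the one-step fixed points the sum has one nonzero term. For the 2-cycle the resonance is at $a=3/4$, and $|\psi_1/\psi_0|=2\pm\sqrt3\ne1$. For odd $n$ it is at $a=-1/4$, and $(\psi_1/\psi_0)^3=\pm i$. So the pole is always present, and the Birkhoff coefficient has only countably many zeros. Exclude these and the resonances. Moser's theorem gives islands of area at least $c$ in the variables $w$, and so of true area at least $cK^{-2}$.

(b) Let $\|y\|$ be the distance from $y$ to the integers. Then $12(y-\frac12)^2\le3-6\|y\|$. The set $R\cap U_0$ has area at least $cK^{-2}$ and width $O(1/K)$ in $x$. Hence $\int_R\|y\|\ge cK^{-3}$. By (\ref{bal}),
\[
T\ge3-2/\mu+cK^{-3}=\mu^2+cK^{-3}+O(K^{-4}).
\]

(c) We use a cubic tangency. It is known that such tangencies produce cubic H\'enon maps~\cite{GGO}; here the rescaling is explicit. Take $n=2m$, all $s_j=1$, and $0\le\Delta\le K^{-1/2}$. Let $\zeta\sim(\pi K)^{-1/2}$ solve $2\zeta+\Delta-q(\zeta)=-1$. Define $t>0$ by $v(\frac14+\zeta)=-t^{-2}$, so that $t\asymp K^{-1/4}$. Put $b=\pi K(\Delta-\zeta)$. As $\Delta$ runs through its range, $b$ passes from large negative to large positive values. So we can choose $K$ with $b=\frac34-\frac{11}4t^2$. Then $K-2\pi m=2\pi\Delta\asymp K^{-1/2}$.

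Consider orbits with $\pi K\xi_{3i}=1+z_i$, $\pi K\xi_{3i+1}=1+z_i'$ and $\xi_{3i+2}$ close to $\zeta$. Eq.~(\ref{rec}) at time $3i+2$ gives $\pi K(\xi_{3i+2}-\zeta)=-t^2(z_i'+z_{i+1}+2)+O(t^6)$. The other two equations become
\begin{align*}
z_i'&=b-z_i^2+t^2(z_{i-1}'+z_i+2)+O(t^6),\\
z_i&=b-z_i'^2+t^2(z_i'+z_{i+1}+2)+O(t^6).
\end{align*}
Put $z_i=\frac12+tX$ and $z_{i-1}'=\frac12-tY$. Solving these equations in turn gives
\begin{align*}
z_i'&=\tfrac12-tX+t^2(\tfrac14-X^2)+t^3(X-Y)+O(t^6),\\
z_{i+1}&=\tfrac12+t(\tfrac32X+2X^3-Y)+O(t^2).
\end{align*}
The estimates hold for bounded complex $X,Y$. So $f^3$ converges, with all derivatives, to
\[
(X,Y)\mapsto(\tfrac32X+2X^3-Y,\ X).
\]
The origin is elliptic and has no resonance of order at most four. Its first Birkhoff coefficient is nonzero, since the only nonlinear term is $2X^3$. Moser's theorem gives an island of area at least $c$ in the variables $(X,Y)$. The true area element is
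\[
dx_{3i-1}\,dx_{3i}\asymp t^2\,dx_{3i-2}\,dx_{3i}\asymp t^4K^{-2}\,dX\,dY\asymp K^{-3}\,dX\,dY .
\]
The image of the island with $x\approx\frac14+\zeta$ lies outside $U_0\cup U_{1/2}$. \qed

\section{Conclusions}

At large $K$, the neighborhoods of the classical orbits of periods 1, 2 and 4 account for the whole complement of the chaotic sea, up to an area $K^{-3+\varepsilon}$. No other family of islands reaches the order $K^{-2}$, and islands of period 3 attain the next order, $K^{-3}$. The relations $T=\mu^\gamma$ of Ref.~\cite{S} hold with this accuracy in the ranges listed in Theorem~\ref{t2}. Where two families coexist, they must be replaced by Eq.~(\ref{two}).

Ref.~\cite{S} also suggested measuring the chaotic volume by means of a time average. Eq.~(\ref{univ}) does this for every large $K$, without knowledge of which islands are present.

The results are asymptotic. We have not estimated $K_0(\varepsilon)$, and the proofs do not cover the values $K\le30$ examined numerically in Ref.~\cite{S}. Whether the factor $K^\varepsilon$ can be removed remains open.

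\end{document}
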